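\documentclass[11pt,oneside]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\mc}{\mathcal}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PR}{{\rm PSL}(2,\mathbb R)}
\newcommand{\PC}{{\rm PSL}(2,\mathbb C)}
\newcommand{\GL}{{\rm GL}}
\newcommand{\Isom}{{\rm Isom}}
\newcommand{\Stab}{{\rm Stab}}
\newcommand{\hd}{\hat d}
\newcommand{\Lw}{\Lambda^\omega}

\begin{document}

\title[Discrete representations into rank one Lie groups]
{Discrete representations of finitely generated groups into $\PC$ and other
rank one Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that all discrete representations of a finitely generated group into
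$\PC$ factor through finitely many graphs of Kleinian groups and virtually
abelian groups, with no restriction on covolume or torsion. The analogous
statement holds in every rank one symmetric space if torsion is bounded, and
without such a bound it holds exactly in dimensions two and three. As an
application, $\PC$-discrete limit groups are coherent, and in particular
finitely presented, and their abelian subgroups are finitely generated.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The discrete representations of a finitely generated group $G$ into a Lie group
are usually far from faithful, and their images can fall into infinitely many
isomorphism classes. For $\PR$, Liang \cite[Theorem 1.1]{Liang} showed that they
are nevertheless controlled by finitely many groups: each of them factors
through a member of a finite list of Fuchsian groups amalgamated with virtually
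cyclic abelian groups. We prove a theorem of this kind for $\PC$, and we decide
for which rank one symmetric spaces it holds. The most important case of our
main result (Theorem \ref{main}) is the following.

\begin{theorem}\label{introC}
Let $G$ be a finitely generated group. There are finitely many groups
$\Gamma^1,\dots,\Gamma^n$ such that every discrete representation
$f:G\to\PC$ factors as $G\to\Gamma^j\to f(G)$ for some $j$. Each $\Gamma^j$ is
linear and is the fundamental group of a finite graph of groups in which every
vertex group is finitely generated and is Kleinian or virtually abelian, and
every edge group is finite or is maximal elementary in a Kleinian vertex group.
\end{theorem}

In dimension two, Fuchsian groups of bounded rank have finitely many topological
types apart from the orders of their cone points, so it is enough to study the
fillings of one orbifold. There is no such reduction in dimension three, where
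lattices of rank two already have arbitrarily large covolume. Our argument
does not need one, and it works in all rank one spaces.

\begin{theorem}\label{introX}
Let $X$ be a rank one symmetric space of noncompact type. In Theorem
\ref{introC}, replace $\PC$ by $\Isom(X)$, Kleinian groups by discrete subgroups
of $\Isom(X)$, and virtually abelian by virtually nilpotent. The resulting
statement is true if and only if $\dim X\le3$. For every $X$ and $m$, it is
true for the discrete representations whose images have no element of finite
order greater than $m$.
\end{theorem}

A \emph{$\PC$-discrete limit group} is the quotient of a finitely generated
group by the stable kernel of a sequence of discrete representations into $\PC$.
The next theorem extends \cite[Theorem 1.2]{Liang}, which concerns $\PR$.

\begin{theorem}\label{limit}
Every $\PC$-discrete limit group is coherent, and in particular finitely
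presented. Its abelian subgroups are finitely generated.
\end{theorem}

This cannot be extended to $\Isom(\mathbb H^n)$ for $n\ge4$, which has finitely
generated discrete subgroups that are not finitely presented \cite{BM}. For
hyperbolic $3$-manifolds we can put the factoring groups in the same form as in
dimension two (see Definition \ref{amalgam}).

\begin{theorem}\label{torsionfree}
Let $G$ be a finitely generated group. There are finitely many groups of the
form $\Gamma*_{\bar P}\bar A$, with $\Gamma$ a torsion-free geometrically finite
Kleinian group, the $P_j$ maximal abelian in $\Gamma$, and the $A_j$ finitely
generated free abelian, such that every discrete representation $f:G\to\PC$ with
torsion-free image factors as $G\to\Gamma*_{\bar P}\bar A\to f(G)$ through one of
them.
\end{theorem}

We also obtain this form, with torsion allowed, for the Dehn fillings of a fixed
lattice (Theorem \ref{filling}). In dimension two this recovers Liang's
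factorization theorem \cite[Theorem 2.5]{Liang}, from which he deduces his
Theorem 1.1. For Kleinian groups with both torsion and unbounded covolume we do
not prove that the graph of groups in Theorem \ref{introC} can be reduced to one
with a single Kleinian vertex.

The closest earlier result in dimension three is due to Liu \cite{Liu}, who
proved a finite factorization theorem for torsion-free Kleinian groups of
uniformly bounded covolume, building on the drilling theorem of Agol and Liu
\cite{AL}. Theorem \ref{torsionfree} removes the bound on covolume, and Theorems
\ref{introC} and \ref{filling} allow torsion. Groves, Hull and Liang \cite{GHL}
proved that the family of all $3$-manifold groups is equationally Noetherian.
For Kleinian groups that property follows from the Hilbert basis theorem, and it
does not by itself describe the limit groups.

Unlike the proof in \cite{Liang}, our proof of the factorization theorems uses
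neither $\mathbb R$-trees nor the shortening argument. It starts from the fact
that a straightened presentation complex has bounded area, which was exploited
by Cooper \cite{Cooper} and by Agol and Liu \cite{AL}; see also \cite{DP}. We
cut the complex by an averaging argument in the tradition of Federer and Fleming
(compare \cite{Pap}) and apply Dunwoody's bound on tracks \cite{Dun}. Collapsing
the thin parts goes back to Farb \cite{Farb}. The forest of Section \ref{s:forest}
is a relative of the Groves--Manning--Wilton splitting in \cite[Section
5]{Liang} and of the splittings in \cite{GHL}. The appendix uses generic bending
in the spirit of Shalen \cite{Shalen}. Theorem \ref{limit} also relies on the
theory of limit groups over relatively hyperbolic groups \cite{Groves,KM}.

Section \ref{s:statement} contains the precise statements and the idea of the
proof. Sections \ref{s:thin} to \ref{s:proof} prove Theorems \ref{introC} and
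\ref{introX}. Section \ref{s:amalgam} treats Dehn fillings and torsion-free
groups, and Section \ref{s:limit} treats limit groups.

\section{Statement of the factorization theorems}\label{s:statement}

Let $X$ be a rank one symmetric space of noncompact type, scaled to have
curvature at most $-1$. The adjoint representation embeds $\Isom(X)$ in some
$\GL(d,\mathbb R)$. A discrete subgroup is \emph{elementary} if it is virtually
nilpotent; equivalently, it preserves a point of $X\cup\partial X$ or a geodesic.
Elementary groups are finitely generated. By the Margulis lemma and Bieberbach's
theorem, there is $c=c(X)$ such that each of them has a subgroup of index at most
$c$ that is nilpotent of class at most $c$, and abelian if $X$ is real hyperbolic.
See \cite{Bow} and \cite[Section 4.1]{ThBook}.

\begin{definition}
A family $\mc L$ of discrete subgroups of $\Isom(X)$ is \emph{admissible} if
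$\dim X\le3$, or if there is a common bound on the orders of the finite order
elements of its members.
\end{definition}

\begin{definition}\label{typeX}
A finite graph of groups has \emph{type $X$} if its vertices are divided into
discrete and nilpotent vertices so that the following hold.
\begin{enumerate}
\item The group of a discrete vertex is a finitely generated discrete subgroup of
$\Isom(X)$. The group of a nilpotent vertex is finitely generated and virtually
nilpotent, and is virtually abelian if $X$ is real hyperbolic.
\item An edge with infinite group joins a discrete vertex to a nilpotent vertex,
and its group is maximal elementary in the discrete vertex group. Distinct such
edges at a discrete vertex give non-conjugate subgroups.
\end{enumerate}
\end{definition}

\begin{theorem}\label{main}
Let $G$ be finitely generated and let $\mc L$ be admissible. There are finitely
many linear groups $\Gamma^1,\dots,\Gamma^n$, each the fundamental group of a graph
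of groups of type $X$, such that every homomorphism from $G$ to a group
$\Lambda\in\mc L$ factors as $G\to\Gamma^j\to\Lambda$ for some $j$. If the members
of $\mc L$ lie in $\PC$, the discrete vertex groups can be taken in $\PC$.
\end{theorem}

\begin{proposition}\label{sharp}
If $\dim X\ge4$, then the conclusion of Theorem \ref{main} fails for some finitely
presented $G$ when $\mc L$ is the family of all discrete subgroups.
\end{proposition}

Together these give Theorems \ref{introC} and \ref{introX}. Fix a non-principal
ultrafilter $\omega$ on $\mathbb N$. ``Almost all $i$'' always refers to $\omega$.
Given groups $\Lambda_i\in\mc L$, we write $\Lw$ for their ultraproduct. A sequence
of homomorphisms $\beta_i:B\to\Lambda_i$ has a \emph{limit} $\beta:B\to\Lw$. We will
deduce Theorem \ref{main} from its version for sequences.

\begin{theorem}\label{sequence}
Let $G$ be finitely generated, let $\mc L$ be admissible, and let
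$f_i:G\to\Lambda_i\in\mc L$ be homomorphisms. There is a linear group $\Pi$, the
fundamental group of a graph of groups of type $X$, such that $f_i$ factors
through a homomorphism $q_i:\Pi\to\Lambda_i$ for almost all $i$. The limit of the
$q_i$ is injective on each vertex group.
\end{theorem}

\begin{definition}\label{amalgam}
Let $P_1,\dots,P_l$ be pairwise non-conjugate subgroups of $\Gamma$, and let $A_j$
be a group containing $P_j$. We write $\Gamma*_{\bar P}\bar A$ for the group
obtained by amalgamating each $A_j$ to $\Gamma$ along $P_j$.
\end{definition}

Let $\Gamma$ be a lattice in $\PR$ or $\PC$, with cusp subgroups $P_1,\dots,P_l$.
A \emph{converging sequence of Dehn fillings} is a sequence of lattices $\Gamma_i$
in the same Lie group, obtained by filling some of the cusps of the quotient
orbifold, such that the quotient maps $\pi_i:\Gamma\to\Gamma_i$ converge to the
identity and $\Gamma_i$ converges geometrically to $\Gamma$. In dimension two a
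filling replaces a puncture by a cone point. In dimension three the core of a
filling may be singular.

\begin{theorem}\label{filling}
Let $\pi_i:\Gamma\to\Gamma_i$ be a converging sequence of Dehn fillings, let $G$ be
finitely generated, and let $f_i:G\to\Gamma_i$ be homomorphisms. There are groups
$A_j$ containing $P_j$ with finite index such that, for almost all $i$, the map
$f_i$ factors through an extension $\Gamma*_{\bar P}\bar A\to\Gamma_i$ of $\pi_i$.
In dimension two $A_j\cong\Z\oplus\Z/a_j\Z$. If the $\Gamma_i$ are torsion-free,
then $A_j$ is free abelian.
\end{theorem}

Two elementary lemmas will be used repeatedly.

\begin{lemma}\label{hilbert}
\begin{enumerate}
\item For each finitely generated group $G$ and each $D$, there are a finitely
presented group $\hat G$ and an epimorphism $\hat G\to G$ through which every
homomorphism $\hat G\to\GL(D,\C)$ factors.
\item For each finitely generated subgroup $H\le\Lw$ there are homomorphisms
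$r_i:H\to\Lambda_i$, defined for almost all $i$, whose limit is the inclusion.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Hilbert basis theorem, finitely many relators of $G$ have the same
solutions in $\GL(D,\C)$ as all the relators. This proves (1). For (2), apply (1)
to $H$ with $D=d$. The finitely many relators of $\hat H$ hold on representatives
of the generators for almost all $i$.
\end{proof}

In particular, if $B$ is finitely generated and $\beta_i:B\to\Lambda_i$ has limit
$\beta$, then $\beta_i$ factors through $\beta(B)$ for almost all $i$.

\begin{lemma}\label{replace}
Let $G$ be the fundamental group of a graph of groups $\mathbb A$, whose edge maps
need not be injective, and let $f:G\to\Lambda$ be a homomorphism. Suppose that the
restriction of $f$ to each vertex group $A_v$ factors through a homomorphism
$\beta_v:B_v\to\Lambda$ that is injective on the image of each incident edge group.
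Then there is a graph of groups $\mathbb B$ with the same underlying graph, vertex
groups $B_v$, edge groups $A_e/\ker(f|_{A_e})$ and injective edge maps, such that
$f$ factors through a homomorphism $\pi_1\mathbb B\to\Lambda$ extending the
$\beta_v$.
\end{lemma}

\begin{proof}
The maps from $A_e$ to the two adjacent groups $B_v$ both have kernel
$\ker(f|_{A_e})$. This defines $\mathbb B$. On the stable letters, use $f$.
\end{proof}

The idea of the proof of Theorem \ref{sequence} is as follows. Suppose first that
$G$ is finitely presented. A presentation complex maps to $X/\Lambda$ with bounded
area, so it can be cut along a graph of bounded total length into regions that
are either small or contained in a thin part. The short components of this graph
carry finite subgroups of $\Lambda$, and there are boundedly many long ones. It
follows that $f$ factors through one of finitely many graphs of groups with
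finite edge groups, in which each vertex group is generated by elements that have
bounded displacement once the thin parts are collapsed (Section
\ref{s:bounded}). In the ultraproduct, such a vertex group acts on a tree whose
vertices are geometric limits and thin parts (Section \ref{s:forest}). This gives
$\Pi$. Finally, $\Pi$ is linear of a degree that does not depend on $G$, so Lemma
\ref{hilbert}(1) removes the assumption of finite presentation.

\section{Thin parts}\label{s:thin}

Fix an admissible family $\mc L$. Put $m=12$ if $\dim X\le3$, and otherwise let $m$
bound the orders of the finite order elements. An element is \emph{large} if its
order is greater than $m$ or infinite.

Every large element $\gamma$ of $\Lambda\in\mc L$ lies in a unique maximal
elementary subgroup. If $\gamma$ has infinite order, this is the stabilizer of its
axis or of its parabolic fixed point. Otherwise $\dim X\le3$ and $\gamma^2$ is a
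rotation of order at least $7$. By the classification of elementary groups in
these dimensions, every elementary subgroup containing $\gamma$ preserves the
center or the axis of that rotation, and the subgroup is its stabilizer.

Fix a base point $o\in X$.

\begin{proposition}\label{thin}
There is a neighborhood $\mc U$ of the identity in $\Isom(X)$ such that each
$\Lambda\in\mc L$ has an invariant collection $\mc V=\mc V(\Lambda)$ of non-empty
closed convex subsets of $X$ with the following properties.
\begin{enumerate}
\item Distinct members are at distance at least $4$.
\item The stabilizer of each member is a maximal elementary subgroup. A large
element stabilizes at most one member.
\item If $x$ lies in the interior of no member and $g\in\Isom(X)$ takes $x$ to $o$,
then $g\Lambda g^{-1}\cap\mc U=\{1\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mu$ be a Margulis constant. For a maximal elementary subgroup $E\le\Lambda$,
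let $M_E$ be the set of points moved at most $\mu$ by some large element of $E$.
By the Margulis lemma and the uniqueness above, the sets $M_E$ are disjoint.

Let $\kappa$ be a large integer. Let $\Theta_E$ be the set of points moved at most
$1/\kappa$ by some element of $E$ that lies in the identity component of
$\Isom(X)$ and has order greater than $m\kappa$, possibly infinite. Displacement
functions are convex, and these elements share an axis, a center or a parabolic
fixed point. So if $\Theta_E$ is non-empty, it is star-shaped about a point of
$X\cup\partial X$, and hence uniformly quasiconvex. By \cite[Proposition
2.5.4]{Bow}, its closed convex hull $V_E$ lies within a distance $\sigma=\sigma(X)$
of $\Theta_E$. Let $\mc V$ consist of the non-empty sets $V_E$.

The isometries moving a point $x$ at most $1$ form a compact set. Thus if $\kappa$
is large enough, the pigeonhole principle shows that any isometry $\gamma$ moving
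$x$ at most $1/\kappa$ has a power $\gamma^j$, with $1\le j\le\kappa$, that moves
every point of $B(x,\sigma+2)$ at most $\mu$. If $\gamma$ has order greater than
$m\kappa$, this power is large. So $M_E$ contains the $2$-neighborhood of $V_E$,
which proves (1). The stabilizer of $V_E$ is the normalizer of $E$, which is $E$.
This gives (2).

Choose $\mc U$ in the identity component so that its non-trivial elements have
order greater than $m\kappa$ and move $o$ less than $1/\kappa$. If the conclusion of
(3) fails, then $x$ is in the interior of some $\Theta_E$.
\end{proof}

Any sufficiently large $\kappa$ works. For subgroups of $\PR$ or $\PC$, the set
$\Theta_E$ is already convex: it is a ball, a round tube or a horoball.

A point is \emph{thick} if it lies in the interior of no member of $\mc V$. By (3)
and compactness, there is a function $\nu$, depending only on $\mc L$, such that
at most $\nu(r)$ elements of $\Lambda$ move a given thick point at most $r$. Hence
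\begin{equation}\label{count}
\#\{\lambda\in\Lambda: d(x,\lambda y)\le r\}\le\nu(2r)
\qquad\text{for $x$ thick and $y\in X$.}
\end{equation}
Put $N=\nu(1)$.

\begin{lemma}\label{finite}
If $x$ is thick, the elements of $\Lambda$ moving $x$ at most $1/N$ generate a group
of order at most $N$, all of whose elements move $x$ at most $1$.
\end{lemma}

\begin{proof}
Words of length at most $N$ in these elements move $x$ at most $1$, so they
represent at most $N$ elements. The balls in the word metric therefore stop
growing before radius $N$.
\end{proof}

Let $\hd$ be the largest pseudo-metric on $X$ that is at most $d$ and gives every
member of $\mc V$ diameter zero. It is $\Lambda$-invariant.

\section{Bounded splittings}\label{s:bounded}

In this section $G$ is finitely presented. A quantity is \emph{bounded} if it has
an upper bound that depends only on $G$ and $\mc L$. Our goal is the following.

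\begin{proposition}\label{bounded}
There are a constant $M$ and a finite collection $\mc B$ of finite graphs of groups,
with edge groups of order at most $N$ and with a finite generating set chosen in
each vertex group, such that the following holds. If $\Lambda\in\mc L$ is
non-elementary, every $f:G\to\Lambda$ factors through a homomorphism
$\beta:\pi_1\mathbb B\to\Lambda$, for some $\mathbb B\in\mc B$, such that
\begin{enumerate}
\item $\beta$ is injective on the edge groups;
\item for each vertex $v$ there is a thick point $z_v$ with
$\hd(z_v,\beta(s)z_v)\le M$ for all chosen generators $s$ of $B_v$.
\end{enumerate}
\end{proposition}

Fix a finite simplicial $2$-complex $K$ with fundamental group $G$ in which every
edge lies in a triangle. Let $n_K$ be its number of triangles and $\tilde K$ its
universal cover. Fix $\Lambda$ and $f$.

\subsection*{Straightening}
Let $u(x)$ be the minimum of $1$ and the distance from $x$ to $\bigcup\mc V$. Since
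$\Lambda$ is non-elementary, $\mc V$ is empty or has more than one member. So
$\{u=1\}$ has non-empty interior. Map the vertices of $\tilde K$ into this interior,
$f$-equivariantly. The vertices of a triangle lie in three different orbits, so
for a generic choice their images are not collinear. Give each triangle the
metric of its comparison triangle in $\mathbb H^2$. As $X$ is ${\rm CAT}(-1)$, the
map extends to an equivariant $1$-Lipschitz map $h:\tilde K\to X$ that takes edges
isometrically to geodesics \cite{LS}. Let $\bar h:K\to X/\Lambda$ be the induced
map. We regard $u$ as a function on $K$.

Each triangle has area less than $\pi$. Hence there is a bounded $\alpha$ such that,
for some $\eta<1/8$ depending on $f$, the complex $K$ has a subdivision $K'$ into at
most $\alpha\eta^{-2}$ geodesic triangles of diameter at most $\eta$. To construct it,
cut each triangle by the Voronoi tiling of a maximal $\eta/2$-separated subset of
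$\mathbb H^2$, and cone off the resulting convex polygons, using on each edge of
$K$ the vertices that come from all adjacent triangles. The tiles have boundedly
many sides, and the edges of $K$ account for only $O(\eta^{-1})$ triangles as
$\eta\to0$.

Let $\psi$ be a $1$-Lipschitz function on $K$, and let $t$ be a number that is not
its value at any vertex of $K'$. Mark a point inside every edge of $K'$ at whose ends
$\psi-t$ has opposite signs. In each triangle of $K'$ with two marked points, join
them by a segment. We call the resulting graph the \emph{$t$-level} of $\psi$. It has
a product neighborhood, and it divides $K$ into a closed \emph{lower side}, where
$\psi\le t+\eta$, and a closed \emph{upper side}, where $\psi\ge t-\eta$. A triangle of
$K'$ meets the $t$-level only for $t$ in an interval of length at most $\eta$, and it
then contributes at most $\eta$ to the length. So each triangle contributes at most
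$\eta^2$ to the integral of the length over $t$, and this integral is at most
$\alpha$. We take all marked points in general position.

\subsection*{Cutting}
Choose $t\in[1/4,3/4]$ so that the $t$-level of $u$ has length at most $2\alpha$. Let
$Q$ be its lower side, together with every disc bounded by a closed curve of the
level that lies inside a single triangle of $K$. Write $\partial Q$ for the frontier
of $Q$. On $\partial Q$ and outside $Q$ we have $u>1/8$, so $h$ takes these points, and
points close to them, to thick points. No vertex of $K$ lies in $Q$.

\begin{lemma}\label{discs}
Let $\Delta$ be a triangle of $K$. Each component of $Q\cap\Delta$ is a disc meeting
each side of $\Delta$ in at most one interval. At most one component meets all
three sides. A lift of any of these intervals is mapped into the $1$-neighborhood
of a single member of $\mc V$.
\end{lemma}

\begin{proof}
Lift $\Delta$ to $\tilde K$. A component of the lower side is mapped into the
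$1$-neighborhood of a single $V\in\mc V$. The distance to $V$ is convex along a side
of $\Delta$, so the vertices of $K'$ on that side at distance less than $t$ from $V$
are consecutive. The component therefore meets the side in at most one interval.
Adding the discs fills all holes, and it does not join components that meet
$\partial\Delta$. Two disjoint discs meeting all three sides, together with a point
outside $\Delta$, would give a planar embedding of $K_{3,3}$.
\end{proof}

We call these discs \emph{bands} if they meet two sides and \emph{hexagons} if they
meet three. The boundary of a disc that meets $\partial\Delta$ alternates between
\emph{intervals} and arcs of $\partial Q$.

Next choose a maximal $1$-separated set $\{y_j\}$ in $X/\Lambda$, and put
$\psi_j=d(\bar h(\cdot),y_j)$. Lifting to $X$ shows that each point of $X/\Lambda$ is
within distance $4$ of at most $c_1=c_1(X)$ of the $y_j$. So we can choose $r\in[2,3]$
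such that the $r$-levels of all the $\psi_j$ have total length at most $c_1\alpha$.
Every point of $K$ has some $\psi_j\le1$. Hence a connected set missing all these
levels lies on the lower side of one of them, and its image in $X/\Lambda$ has
diameter at most $8$.

Let $Z$ be the union of $\partial Q$ and the parts of these levels that lie outside
$Q$. It is a finite graph of length less than $L=(3+c_1)\alpha$. Let $R$ be a very
thin regular neighborhood of $Z$. The components of $\partial R$ are the edge spaces
of a bipartite graph of spaces structure on $K$. Its vertex spaces are the
components of $R$ and the \emph{regions}, that is, the closures of the components of
$K-R$. A region is either \emph{thin}, meaning a component of $Q$ with a collar
removed, or lies outside $Q$ and has image of diameter at most $8$.

Put $\epsilon=1/(6N)$. A component of $Z$, or of $\partial Q$, is \emph{short} if its
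length is less than $\epsilon$, and \emph{long} otherwise. Each of $Z$ and $\partial Q$
has at most $L/\epsilon$ long components. An edge space is a \emph{cut} if
\begin{enumerate}
\item[(a)] it bounds the neighborhood of a short component of $Z$, or
\item[(b)] it lies in $Q$ and is parallel to a short component of $\partial Q$.
\end{enumerate}
Every edge of $Z$ has two sides, so every cut has length less than $3\epsilon$. Cutting
$K$ open along all the cuts divides it into \emph{pieces}. The number of pieces is not
bounded, but the next two lemmas control each of them. For a piece $W$, we also
write $h$ for the induced map from its universal cover $\tilde W$ to $X$.

\begin{lemma}\label{pairs}
Each piece $W$ is a finite regular cell complex, with vertices mapping to thick
points and with its cuts as subcomplexes, for which the following holds. There is
a set $\mc P$ of boundedly many pairs $(x,y)$ of thick points with $\hd(x,y)\le2$ such
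that, whenever $a,b$ are vertices of a closed cell of $\tilde W$, the pair
$(h(a),h(b))$ is within bounded distance of a $\Lambda$-translate of a pair in $\mc P$.
\end{lemma}

\begin{proof}
Either $W$ is a single vertex space, or it consists of neighborhoods of long
components of $Z$, adjacent regions outside $Q$, and thin regions having a long
boundary component. So $W$ contains boundedly many thin regions, and the image of
the rest of $W$ in $X/\Lambda$ is covered by boundedly many balls of radius $L+10$ with
thick centers. Triangulate the rest of $W$ with mesh at most $1$. For each center
choose a lift $x$ and put $(x,x)$ in $\mc P$. This accounts for all cells outside the
thin regions.

In a thin region $Q_0$, take the discs of Lemma \ref{discs} as $2$-cells and the
intervals as $1$-cells. All vertices lie on $\partial Q_0$, whose length is less than
$L$. If $Q_0$ is a disc inside a triangle, one more pair $(x,x)$ suffices. Otherwise
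each $2$-cell has at most three intervals, so any two of its boundary arcs end on a
common interval $J$. Thus any pair of vertices of the cell is joined, by paths of
length less than $L$, to a pair in $\partial J\times\partial J$.

Call two intervals \emph{parallel} if they are joined by a chain of bands. A shortest
such chain uses no band twice. So its two sides are paths in $\partial Q_0$ of length
less than $L$, and they join the ends of one interval to the ends of the other. The
chain lifts to $\tilde W$. If $Q_0$ contains no hexagon, all its intervals are
parallel, because it is connected. Otherwise each interval is parallel to an
interval of a hexagon. There are therefore at most $3n_K$ classes of parallel
intervals in $Q_0$. Choose a lift $J$ of one interval in each class, and add the four
pairs of $h(\partial J)\times h(\partial J)$ to $\mc P$. They satisfy $\hd\le2$ by Lemma
\ref{discs}.
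\end{proof}

For a finite symmetric set $S\subset\Lambda$ containing $1$, define
\[
B(S)=\big\langle\,[s]\ (s\in S)\ \big|\ [s][s']=[ss']\text{ whenever }s,s',ss'\in S\,
\big\rangle .
\]
The natural map $p:B(S)\to\Lambda$ is injective on the generating set $[S]$. For a given
bound on $|S|$, there are only finitely many such presentations.

\begin{lemma}\label{labels}
For each piece $W$ there are a set $S$ as above of bounded size, a thick point $z$
with $\hd(z,sz)$ bounded for all $s\in S$, and a homomorphism $\phi:\pi_1W\to B(S)$
such that $p\circ\phi$ is conjugate to the map $\pi_1W\to\Lambda$ induced by $f$. For
each cut $\tau$ on the boundary of $W$, the group $\phi(\pi_1\tau)$ is conjugate in
$B(S)$ to a subgroup of order at most $N$ contained in $[S]$.
\end{lemma}

\begin{proof}
By Lemma \ref{pairs} there are boundedly many thick points $z_j$ and a bounded $M_0$
with the following property. To each vertex $a$ of $\tilde W$ we can assign an index
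$j(a)$ and an element $\theta(a)\in\Lambda$ such that
\[
d(h(a),\theta(a)z_{j(a)})\le M_0,\qquad j(ga)=j(a),\qquad\theta(ga)=f(g)\theta(a)
\]
for all $g\in\pi_1W$. Discard unused indices. Adjacent vertices have images at
bounded $\hd$-distance, $W$ is connected, and there are boundedly many indices. So
after replacing the $z_j$ by translates and adjusting $\theta$, we may assume that all
the $z_j$ are at bounded $\hd$-distance from one of them, which we call $z$.

Let $S$ consist of
\begin{enumerate}
\item[(i)] the elements $\theta(a)^{-1}\theta(b)$, for $a,b$ vertices of a closed cell of
$\tilde W$;
\item[(ii)] the elements $\lambda$ with $d(z_j,\lambda z_{j'})\le2M_0+1$ for some $j,j'$.
\end{enumerate}
There are boundedly many elements of type (ii), by \eqref{count}. In (i), the pair
$(h(a),h(b))$ is boundedly close to $(\lambda x,\lambda y)$ for some $(x,y)\in\mc P$ and
$\lambda\in\Lambda$. By \eqref{count}, each of $\theta(a)^{-1}\lambda$ and
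$\theta(b)^{-1}\lambda$ lies in a set of bounded size that does not depend on $a$ or $b$.
So $|S|$ is bounded. The triangle inequality bounds $\hd(z,sz)$ for both types.

Label the edge of $\tilde W$ from $a$ to $b$ by $[\theta(a)^{-1}\theta(b)]$. These labels
descend to $W$. Going around a $2$-cell from a vertex $a$, the partial products of the
labels are the generators $[\theta(a)^{-1}\theta(b)]$, by (i). So the full product is
trivial, and the labels define $\phi$. If $a_0$ is the base vertex, then
$p\phi(g)=\theta(a_0)^{-1}f(g)\theta(a_0)$.

Finally, move the base point to a vertex $a$ over $\tau$. The group $\pi_1\tau$ is
generated by edge loops $g$ of length less than $6\epsilon=1/N$. Each vertex $b$ on the
lift of such a loop has $d(h(a),h(b))\le1$, so $\theta(a)^{-1}\theta(b)$ has type (ii).
Multiplying the labels in order gives $\phi(g)=[\theta(a)^{-1}f(g)\theta(a)]$. The
elements $f(g)$ lie in the finite group $F$ given by Lemma \ref{finite} at $h(a)$. All
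elements of $\theta(a)^{-1}F\theta(a)$ have type (ii), so the corresponding generators
form a subgroup of $B(S)$ isomorphic to $F$. It contains $\phi(\pi_1\tau)$.
\end{proof}

To bound the number of vertices we use Dunwoody's resolution, in the following
form; see also \cite{BF}.

\begin{lemma}\label{dunwoody}
There is $n=n(G)$ such that, for every action of $G$ without inversions on a tree
$T_0$, there is a $G$-tree $T_1$ with at most $n$ orbits of edges and the following
property. For each vertex $v$ of $T_1$, the stabilizer of $v$ fixes a vertex $v_0$ of
$T_0$ such that the stabilizer of each edge at $v$ fixes an edge at $v_0$.
\end{lemma}

\begin{proof}
Map $\tilde K$ equivariantly to $T_0$, taking vertices to vertices and edges to
geodesics, so that the preimage of the midpoints of the edges is a pattern of
tracks. The dual tree maps simplicially to $T_0$, so it has the stated property.
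Erase the valence two vertices that correspond to product regions between parallel
tracks. This does not change the remaining stabilizers. By \cite[Theorem 2.2]{Dun},
$K$ carries only boundedly many disjoint, pairwise non-parallel tracks.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bounded}]
Apply van Kampen's theorem to the decomposition of $K$ into pieces. By Lemmas
\ref{labels} and \ref{replace}, $f$ factors through the fundamental group of a graph
of groups $\mathbb B_0$ with vertex groups of the form $B(S)$. Its edge groups have order
at most $N$, inject in $\Lambda$, and are conjugate in each adjacent vertex group to a
subgroup contained in $[S]$.

Apply Lemma \ref{dunwoody} to the action of $G$ on the Bass--Serre tree of
$\mathbb B_0$. We obtain a splitting of $G$ with at most $n$ edges. Each of its vertex
groups maps into a conjugate of some $B(S)$, and the incident edge groups map into
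edge stabilizers at that vertex. Lemma \ref{replace} now gives a graph of groups
$\mathbb B$ with at most $n$ edges and vertex groups of the form $B(S)$, and a map $\beta$
through which $f$ factors. On each vertex group $\beta$ is conjugate to $p$, so (1) and
(2) hold, with $z_v$ a translate of the point $z$ of Lemma \ref{labels}.

Composing an edge map with an inner automorphism of its vertex group does not change
the isomorphism type of a graph of groups. So we may assume that all edge maps take
values in the sets $[S]$. This leaves finitely many possibilities for $\mathbb B$.
\end{proof}

\section{The forest $\mc T$}\label{s:forest}

Fix a sequence $\Lambda_i\in\mc L$. The group $\Lw$ acts on the ultrapower of $X$, whose
points are sequences $x=(x_i)$ up to agreement for almost all $i$. Distances between
such points, for $d$ or $\hd$, are $\omega$-limits and may be infinite. A \emph{galaxy} is
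a class of points at finite $d$-distance from each other. A point is \emph{thick} if
almost all $x_i$ are thick for $\Lambda_i$, and a galaxy is \emph{thick} if it contains a
thick point. A \emph{thin part} is the ultraproduct $V$ of a sequence
$V_i\in\mc V(\Lambda_i)$.

Let $\mc T$ be the bipartite graph whose vertices are the thick galaxies and the thin
parts, with an edge joining a galaxy to each thin part that it meets. The group $\Lw$
acts on $\mc T$.

\begin{lemma}\label{forest}
The graph $\mc T$ is a forest. Two thick points are at finite $\hd$-distance if and only
if their galaxies lie in the same component of $\mc T$.
\end{lemma}

\begin{proof}
Suppose that $\mc G_0,V^1,\mc G_1,\dots,V^n,\mc G_n=\mc G_0$ is an embedded cycle, and
consider nearest point projection to $V^1$. It is $1$-Lipschitz, so it maps each galaxy
into a galaxy. In a ${\rm CAT}(-1)$ space, the projection of one convex set to another
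at distance at least $4$ has uniformly bounded diameter. So each $V^j$ with $j\ne1$ is
also mapped into a galaxy. Following the cycle from $\mc G_1$ to $\mc G_n$, we see that
$\mc G_1$ and $\mc G_0$ are mapped into the same galaxy. Both meet $V^1$, where the
projection is the identity. Hence $\mc G_0=\mc G_1$, a contradiction.

A path in $\mc T$ clearly gives finite $\hd$-distance. Conversely, two points at bounded
$\hd$-distance are joined by a chain that alternates between moves inside members of
$\mc V(\Lambda_i)$ and geodesic segments of bounded total length. By Proposition
\ref{thin}(1) we may assume that the number of segments is bounded. Each segment
contains a thick point, so the limit of these chains is a path in $\mc T$.
\end{proof}

\begin{lemma}\label{stabilizers}
\begin{enumerate}
\item The stabilizer of a thick galaxy is isomorphic to a discrete subgroup of
$\Isom(X)$, namely a geometric limit of conjugates of the $\Lambda_i$.
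\item The stabilizer of a thin part is virtually nilpotent, and is virtually abelian
if $X$ is real hyperbolic.
\item An element of infinite order fixes at most one thin part. If $H$ fixes a thick
galaxy and $H\cap\Stab(V)$ is infinite, then this intersection is a maximal elementary
subgroup of $H$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $x$ be a thick point of the galaxy. Choose $g_i$ in the identity component of
$\Isom(X)$ with $g_ix_i=o$. The map $(\lambda_i)\mapsto\lim_\omega g_i\lambda_ig_i^{-1}$ is
a homomorphism from the stabilizer onto the geometric limit. By Proposition
\ref{thin}(3), no non-trivial element is mapped into the interior of $\mc U$.

(2) The stabilizer is an ultraproduct of elementary groups, and these satisfy uniform
bounds on index and class.

(3) If $\gamma$ has infinite order, then almost all $\gamma_i$ are large. This gives the
first claim. If $H\cap\Stab(V)$ is infinite, it contains such an element $\gamma$. Let
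$E\le H$ be an elementary subgroup containing $\gamma$, and let $r_i:E\to\Lambda_i$ be as
in Lemma \ref{hilbert}. For almost all $i$, the group $r_i(E)$ is elementary and contains
the large element $\gamma_i\in\Stab(V_i)$. So $r_i(E)\le\Stab(V_i)$, and
$E\le\Stab(V)$.
\end{proof}

\begin{corollary}\label{split}
A finitely generated subgroup $H\le\Lw$ that preserves a component of $\mc T$ is the
fundamental group of a graph of groups of type $X$.
\end{corollary}

\begin{proof}
There is an $H$-invariant subtree with finite quotient. Its edge stabilizers are
elementary, hence finitely generated. So its vertex stabilizers are finitely
generated too. The conditions of Definition \ref{typeX} follow from Lemma
\ref{stabilizers}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s:proof}

\begin{proposition}\label{finiteedges}
Let $G$ be finitely generated, and let $f_i:G\to\Lambda_i\in\mc L$ be homomorphisms to
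non-elementary groups. There are a linear group $\Pi$ and homomorphisms
$q_i:\Pi\to\Lambda_i$, with limit $q$, such that
\begin{enumerate}
\item $f_i$ factors through $q_i$ for almost all $i$;
\item $\Pi$ is the fundamental group of a finite graph of groups with finite edge groups
and finitely generated vertex groups $H_v$;
\item $q$ embeds each $H_v$ in the stabilizer of a component of $\mc T$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $D=D(d,N)$ be the constant of Lemma \ref{linear}. It depends only on $\mc L$. Let
$\hat G\to G$ be given by Lemma \ref{hilbert}(1) for this $D$, and let
$\hat f_i:\hat G\to\Lambda_i$ be induced by $f_i$.

Apply Proposition \ref{bounded} to $\hat G$. For almost all $i$, the map $\hat f_i$ factors
through a homomorphism $\beta_i:\pi_1\mathbb B\to\Lambda_i$ with one fixed $\mathbb B$. The
limit $\beta$ is injective on the finite edge groups. The chosen generators of $B_v$ move
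a thick point a finite $\hd$-distance. So by Lemma \ref{forest}, the group
$H_v=\beta(B_v)$ preserves a component of $\mc T$.

By Lemma \ref{replace}, $\beta$ factors through a homomorphism $q:\Pi\to\Lw$, where $\Pi$ is
obtained from $\mathbb B$ by replacing each $B_v$ with $H_v$. By Lemma \ref{hilbert}(2),
almost every $\beta_i$ factors through $\beta(\pi_1\mathbb B)=q(\Pi)$. This defines $q_i$,
and gives homomorphisms $\hat\phi_i:\hat G\to\Pi$ with $\hat f_i=q_i\circ\hat\phi_i$.

The group $q(\Pi)$ is a finitely generated group of $d\times d$ matrices over an
ultrapower of $\mathbb R$. Its entries lie in a finitely generated field of
characteristic zero, so it embeds in $\GL(d,\C)$. By Lemma \ref{linear}, $\Pi$ embeds in
$\GL(D,\C)$. By the choice of $\hat G$, each $\hat\phi_i$ therefore factors through $G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sequence}]
If almost all $\Lambda_i$ are elementary, let $\Pi$ be the image of $G$ in $\Lw$, regarded
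as a single nilpotent vertex, and use Lemma \ref{hilbert}(2). Otherwise take $\Pi$ from
Proposition \ref{finiteedges}. By Corollary \ref{split}, each $H_v$ has a splitting of
type $X$. Finite subgroups fix vertices in any action on a tree without inversions. So
these splittings refine the splitting of $\Pi$ over finite groups, and the result has
type $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A finitely generated linear group is a group of matrices over a finitely generated
commutative ring, so there are countably many up to isomorphism. List those that have
the form required by the theorem. If no finite subcollection works, choose
$f_i:G\to\Lambda_i\in\mc L$ that factors through none of the first $i$ groups on the
list. This contradicts Theorem \ref{sequence}. For the last assertion, note that
geometric limits of subgroups of $\PC$ lie in $\PC$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
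If $\dim X\ge4$, then $\Isom(X)$ contains a circle $C$ that commutes with a closed
subgroup $S$ isomorphic to $\PR$ or ${\rm SL}(2,\mathbb R)$. In the real case use
${\rm SO}_0(2,1)\times{\rm SO}(2)$. In the complex and quaternionic cases use
${\rm U}(1,1)$. For the Cayley plane, lift the real example to ${\rm Spin}(8,1)$.

Let $\Delta\le S$ be the preimage of the $(2,3,7)$ triangle group. It has property FA
\cite{Serre}. Let $G=\Delta\times\langle z\rangle$ with $z$ of infinite order. Let $f_k$ be
the inclusion on $\Delta$ and send $z$ to an element of order $k$ in $C$. Each $f_k$ is
discrete.

Suppose that $f_k$ factors through $\phi:G\to\Pi$, where $\Pi$ has a splitting of type $X$.
The group $\phi(\Delta)$ fixes a vertex of the Bass--Serre tree. It is not virtually
nilpotent, so this vertex is unique and discrete. Hence $\phi(z)$ fixes the same vertex.
It centralizes a non-elementary subgroup of a discrete group, so it has finite order,
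and this order is at least $k$. By Selberg's lemma, the finitely many vertex groups of
$\Pi$ have bounded torsion. So only finitely many $f_k$ factor through any one $\Pi$.
\end{proof}

\section{Amalgamated products}\label{s:amalgam}

Let $\Lambda_i=\Gamma_i$ be a converging sequence of Dehn fillings of $\Gamma$. In
Proposition \ref{thin}, take $\kappa$ larger than the orders of the torsion elements of
$\Gamma$ and the reciprocal of its shortest translation length. For large $i$, the
collection $\mc V(\Gamma_i)$ then consists of the lifts of neighborhoods of the unfilled
cusps and of the filling cores, and the thick part of $X/\Gamma_i$ converges to the
compact thick part of $X/\Gamma$; see \cite[Chapter 5]{ThNotes} and \cite{DM}. We use this
in the following form.
\begin{enumerate}
\item[(a)] We may take $o$ thick, and there is $\rho$ such that every thick point is within
$\rho$ of $\Gamma_io$.
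\item[(b)] There are $l$ orbits in $\mc V(\Gamma_i)$. They are represented by sets $V_i^j$ at
bounded distance from $o$, with stabilizers $\pi_i(P_j)$, and $\partial V_i^j/\pi_i(P_j)$ has
bounded diameter.
\end{enumerate}

Embed $\Gamma$ in $\Lw$ by the limit of the $\pi_i$. By Lemma \ref{stabilizers}(1), it is the
stabilizer of the galaxy of $o$. Let $\mc T_0$ be the component of $\mc T$ containing this
galaxy. Its stabilizer $\Omega$ consists of the elements that move $o$ a finite
$\hd$-distance. By (a), the thick galaxies form a single $\Lw$-orbit. By (b), $\mc T_0/\Omega$
is a star with $l$ edges. Thus
\begin{equation}\label{star}
\Omega=\Gamma*_{\bar P}\bar E,
\end{equation}
where $E_j$ is the ultraproduct of the groups $\pi_i(P_j)$.

\begin{lemma}\label{centralizer}
Let $F\le\Omega$ be finite, and let $t\in\Lw$ satisfy $tFt^{-1}\le\Omega$. There are
$s\in\Omega$ and a finite set $\Sigma\subset\Omega$ such that $s^{-1}t$ and $\Sigma$ centralize
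$F$, and for almost all $i$ the $i$-th coordinates of $\Sigma$ generate the centralizer $Z_i$
in $\Gamma_i$ of the $i$-th coordinate $F_i$ of $F$.
\end{lemma}

\begin{proof}
If $F=1$, take $s=1$ and let $\Sigma$ generate $\Gamma$. Otherwise the fixed set $Y_i$ of $F_i$
is a point or a geodesic. The group $F$ fixes a vertex of $\mc T_0$. Taking the circumcenter
of an orbit in that galaxy or thin part gives points $y_i\in Y_i$ at bounded $\hd$-distance
from $o$. In the same way there are points $y_i'\in t_iY_i$ at bounded $\hd$-distance from $o$.

Let $I_i\subset Y_i$ be a closed fundamental interval for $Z_i$ containing $y_i$. It may be a
point or have infinite length. We claim that its $\hd$-diameter is bounded. For each thick
$y\in I_i$, choose $\lambda_y\in\Gamma_i$ with $d(y,\lambda_yo)\le\rho$. The elements of
$\lambda_y^{-1}F_i\lambda_y$ move $o$ at most $2\rho$. So there are boundedly many
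possibilities for the homomorphism $F_i\to\Gamma_i$ given by conjugation by $\lambda_y^{-1}$.
If $y$ and $y'$ give the same homomorphism, then $\lambda_{y'}\lambda_y^{-1}$ lies in $Z_i$ and
takes $y$ to within $2\rho$ of $y'$. Hence the thick points of $I_i$ project into boundedly
many balls of radius $2\rho$ in $Y_i/Z_i$. They therefore have bounded total length, and the
claim follows.

The pointwise stabilizer of $Y_i$ in $Z_i$ is a finite group of rotations, so it has two
generators. Together with at most two elements $z$ satisfying $zI_i\cap I_i\ne\emptyset$, they
generate $Z_i$. All four move $o$ a bounded $\hd$-distance, and they define $\Sigma$. Choose
$z_i\in Z_i$ with $z_i^{-1}t_i^{-1}y_i'\in I_i$. Then $s=(t_iz_i)$ lies in $\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{filling}]
Take $\Pi$, $q_i$ and $q$ from Proposition \ref{finiteedges}. It suffices to lift almost
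every $q_i$. Since $\pi_i$ is onto, we may change $q_i$ by a conjugation. Each $q(H_v)$ is
conjugate into $\Omega$. So, after conjugating, $q$ is described by embeddings
$H_v\to\Omega$ and one element $t_e\in\Lw$ for each edge $e$, which conjugates one image
$F_e\le\Omega$ of the edge group to the other. The coordinates of these data describe $q_i$
for almost all $i$.

Let $s_e$ and $\Sigma_e$ be given by Lemma \ref{centralizer}. By \eqref{star}, there are
finitely generated groups $P_j\le A_j\le E_j$ such that $\Gamma'=\Gamma*_{\bar P}\bar A$
contains all the $H_v$, $s_e$ and $\Sigma_e$. Lemma \ref{hilbert}(2) gives extensions
$\pi_i':\Gamma'\to\Gamma_i$ of $\pi_i$. For almost all $i$, choose
$z_{e,i}\in\langle\Sigma_e\rangle$ with $\pi_i'(s_ez_{e,i})=t_{e,i}$. The element $s_ez_{e,i}$
conjugates $F_e$ exactly as $t_e$ does. Replacing $t_e$ by it defines a lift
$\Pi\to\Gamma'$ of $q_i$.

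It remains to make $[A_j:P_j]$ finite. We retract $A_j$ onto a fixed subgroup by a map
that depends on $i$ and commutes with $\pi_i'$. If the cusp is unfilled for almost all $i$,
then $\pi_i^{-1}\pi_i'$ retracts $A_j$ onto $P_j$. Otherwise $P_j$ is its translation subgroup
$P^+$, or is $P^+\rtimes\Z/2\Z$ with $\Z/2\Z$ acting by inversion. Correspondingly $A_j$ is
$A^+$ or $A^+\rtimes\Z/2\Z$, where $A^+$ is abelian and $\pi_i'(A^+)=\pi_i(P^+)$. Write
$A^+=A^0\oplus\Z^b$, where $A^0$ contains $P^+$ with finite index. Send each basis element of
$\Z^b$ to an element of $P^+$ with the same image under $\pi_i'$. This retraction onto $A^0$
commutes with inversion, so it extends to $A_j$.

In dimension two, $A^0$ lies in an ultraproduct of cyclic groups, so its torsion subgroup
is cyclic. If the $\Gamma_i$ are torsion-free, then $A_j$ is torsion-free and abelian.
\end{proof}

\begin{proof}[Proof of Theorem \ref{torsionfree}]
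There are countably many groups of the stated form. As in the proof of Theorem
\ref{main}, it suffices to show that every sequence of representations $f_i$ has a
subsequence that factors through one of them. Put $\Lambda_i=f_i(G)$. If almost all
$\Lambda_i$ are abelian, the $f_i$ factor through a fixed free abelian group, which is a
retract of a group of the stated form. If the stabilizer of some thick galaxy is a lattice,
then a subsequence of the $\Lambda_i$ is conjugate to a converging sequence of Dehn fillings
of it \cite[Chapter 5]{ThNotes}, and Theorem \ref{filling} applies. Assume that neither case
occurs.

Take $\Pi$ from Proposition \ref{finiteedges}. Its edge groups are trivial, so it is the free
product of the $H_v$ and a free group. Let $H$ be one of the $H_v$. The stabilizer of its
component of $\mc T$ is the fundamental group of the quotient graph of groups. By Lemma
\ref{hilbert}(2), we may enlarge $H$ to the fundamental group of a finite connected
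subgraph, with the full edge groups and with finitely generated subgroups of the vertex
groups.

Consider a thin vertex $w$ of this subgraph, with group $A_w$, represented by $V$. Each $V_i$
is a round tube or a horoball. Its stabilizer is abelian and each element has constant
displacement on $\partial V_i$. So all edges at $V$ have the same stabilizer $P_w$, consisting
of the elements with finite displacement on $\partial V$. It is non-trivial by the definition
of $V_i$. Thus $H=\Gamma_H*_{\bar P}\bar A$, where $\Gamma_H$ is obtained by replacing each
$A_w$ with $P_w$. If $P_w$ is loxodromic or of rank two in an adjacent Kleinian group, then
$\partial V_i/\Stab(V_i)$ has bounded diameter, and $w$ has valence one. At all other thin
vertices, $P_w$ is a maximal cyclic parabolic subgroup of each adjacent Kleinian group.

By the relative core theorem \cite{McC}, each Kleinian vertex group is the fundamental group
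of a compact orientable irreducible $3$-manifold, in whose boundary the rank two cusps are tori
and the rank one cusps are disjoint annuli. For each $w$ of valence at least two, glue the
corresponding annuli to disjoint longitudinal annuli on a solid torus. We obtain a compact
orientable irreducible manifold $Y_H$ with fundamental group $\Gamma_H$.

By Lemma \ref{stabilizers}(3), a non-trivial element fixes at most one thin vertex. So the
$P_w$ are maximal abelian and pairwise non-conjugate in $\Gamma_H$. For the same reason every
$\Z^2$ subgroup fixes a vertex, and hence is conjugate into a boundary torus of $Y_H$. If
$\Gamma_H$ is non-abelian, then some Kleinian vertex group is non-abelian. None is a lattice,
so $\chi(Y_H)<0$ and $Y_H$ has a boundary component of genus at least two. If $\Gamma_H$ is
abelian, take $Y_H$ to be a ball, a solid torus or a thickened torus, and choose any one
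boundary component.

Form the boundary connected sum of all the $Y_H$ along these components, together with a
handlebody of large genus. The result is compact, orientable and irreducible, it has a boundary
component of genus at least two, and every $\Z^2$ in its fundamental group $\Gamma$ is conjugate
into a boundary torus. By Thurston's hyperbolization theorem \cite{Kap}, $\Gamma$ is isomorphic
to a geometrically finite Kleinian group. The enlarged group $\Pi$ is a free factor of
$\Gamma*_{\bar P}\bar A$, so almost all $f_i$ factor through this group.
\end{proof}

\section{$\PC$-discrete limit groups and MR-diagrams}\label{s:limit}

A group is \emph{toral relatively hyperbolic} if it is torsion-free and hyperbolic relative to
finitely many finitely generated abelian subgroups. Its abelian subgroups, and the centralizers
of its non-trivial elements, are then finitely generated and abelian. We use the following known
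results.
\begin{enumerate}
\item[(A)] A finite graph of coherent groups with finitely generated abelian edge groups has
coherent fundamental group \cite{KS1,KS2}.
\item[(B)] A maximal cyclic subgroup that is not parabolic can be added to the peripheral
structure of a toral relatively hyperbolic group \cite{Osin}. Gluing a maximal parabolic subgroup
to a subgroup of a different maximal parabolic subgroup, by an amalgam or an HNN extension,
preserves relative hyperbolicity \cite[Theorem 0.1]{Dah}.
\item[(C)] A finitely generated group that is fully residually $\Gamma$, where $\Gamma$ is
non-abelian and toral relatively hyperbolic, embeds in a group obtained from $\Gamma$ by finitely
many extensions of centralizers \cite[Theorems D and E]{KM}.
\end{enumerate}

\begin{lemma}\label{toral}
Suppose that the $\Lambda_i$ in Theorem \ref{sequence} lie in $\PC$. Then $\Pi$ has a subgroup of
finite index that is coherent and toral relatively hyperbolic.
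\end{lemma}

\begin{proof}
By Selberg's lemma, $\Pi$ has a torsion-free subgroup $\Pi_0$ of finite index. It inherits a
splitting of type $\mathbb H^3$. Its nilpotent vertex groups embed in ${\rm PSL}(2)$ over an
ultrapower of $\C$ and are torsion-free and virtually abelian, so they are abelian. By the core
theorem and hyperbolization \cite{Kap}, its discrete vertex groups are coherent and isomorphic to
geometrically finite groups, hence toral relatively hyperbolic. So $\Pi_0$ is coherent by (A). At
each discrete vertex the non-trivial edge groups are non-conjugate maximal abelian subgroups, and
by (B) we may take them to be peripheral. Now add the non-trivial edges one at a time using (B).
The trivial edges only contribute free products.
\end{proof}

\begin{proof}[Proof of Theorem \ref{limit}]
A $\PC$-discrete limit group $H$ is a finitely generated subgroup of an ultraproduct $\Lw$ of
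Kleinian groups. Let $r_i:H\to\Lambda_i$ be as in Lemma \ref{hilbert}(2). Each non-trivial
element of $H$ survives under almost all $r_i$. By Theorem \ref{sequence}, almost all $r_i$ factor
through one group $\Pi$. So $H$ is fully residually $\Pi$.

Let $\Pi_0$ be given by Lemma \ref{toral}. Let $H_0$ be the intersection of the subgroups of $H$ of
index at most $[\Pi:\Pi_0]$. It has finite index in $H$, and every homomorphism $H\to\Pi$ takes it
into $\Pi_0$. By (C), $H_0$ embeds in a group obtained from $\Pi_0*\Z*\Z$ by finitely many
extensions of centralizers. By (A) and (B), each extension is again coherent and toral relatively
hyperbolic. So $H_0$ is coherent and its abelian subgroups are finitely generated. Both properties
pass to $H$.
\end{proof}

Makanin--Razborov diagrams were introduced by Sela \cite{Sela} for free groups. Groves
\cite{Groves} constructed a finite such diagram for ${\rm Hom}(G,\Gamma)$ whenever $G$ is finitely
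generated and $\Gamma$ is toral relatively hyperbolic. By (B), the groups in Theorem
\ref{torsionfree} are toral relatively hyperbolic. We conclude:

\begin{corollary}
For each finitely generated group $G$ there are finitely many groups
$\Gamma*_{\bar P}\bar A$ as in Theorem \ref{torsionfree}, each with a finite Makanin--Razborov
diagram for ${\rm Hom}(G,\Gamma*_{\bar P}\bar A)$, such that every discrete representation
$G\to\PC$ with torsion-free image is a homomorphism encoded by one of these diagrams followed by a
discrete representation of $\Gamma*_{\bar P}\bar A$.
\end{corollary}

\appendix
\section{A uniform bound on the degree of linearity}

\begin{lemma}\label{linear}
Let $\Pi$ be the fundamental group of a finite graph of countable groups whose edge groups have
order at most $N$. Suppose that some $q:\Pi\to\GL(d,\C)$ is injective on the vertex groups. Then
$\Pi$ embeds in $\GL(D,\C)$, where $D=\binom{d^2+N^2+N}{d^2}$.
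\end{lemma}

\begin{proof}
Let $W$ be the $D$-dimensional space of polynomials of degree at most $N^2+N$ on $d\times d$
matrices. The group $\GL(d,\C)$ acts faithfully on $W$ by $(gw)(x)=w(xg)$. For a subgroup $C$ of
order at most $N$, put
\[
\mc Q_C=\{(w,\lambda)\in W^C\times(W^*)^C:\lambda(w)=0\},\qquad
\lambda_C(w)=\sum_{c\in C}w(c).
\]
The functional $\lambda_C$ is $C$-invariant. Given $g\notin C$, a product of affine functions gives
$w_0\in W$ that equals $1$ at the identity and vanishes at all other points of $C\cup CgC$. Then
$w=1-\sum_{c\in C}cw_0$ is $C$-invariant, vanishes on $C$, and equals $1$ on $Cg$. Thus
\begin{equation}\label{separate}
(w,\lambda_C)\in\mc Q_C\quad\text{and}\quad\lambda_C(gw)\ne0 .
\end{equation}
In particular $\dim W^C\ge2$, so the quadric $\mc Q_C$ is irreducible.

Subdivide the graph so that it has no loops. Extend $q$ to the group generated by the vertex groups
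and the edges, subject to $\bar e=e^{-1}$ and the usual conjugation relations \cite{Serre}. Let $C_e$
be the image under $q$ of the edge group of $e$, taken at the initial vertex of $e$. For one
orientation of each edge choose $(w_e,\lambda_e)\in\mc Q_{C_e}$, and put
$w_{\bar e}=-q(e)^{-1}w_e$ and $\lambda_{\bar e}=\lambda_e\circ q(e)$. The operator
$R_e=w_e\otimes\lambda_e$ has square zero and commutes with $C_e$. So for each $t\in\C$ there is a
representation $\rho_t$ on $W$ that equals $q$ on the vertex groups and satisfies
\[
\rho_t(e)=(1+tR_e)\,q(e)
\]
for every oriented edge $e$.

Let $g=g_0e_1g_1\cdots e_ng_n$ be a reduced loop with $n\ge1$. The coefficient of $t^n$ in
$\rho_t(g)$ is non-zero provided that all $w_e$ and $\lambda_e$ are non-zero and
\[
\lambda_{e_j}\big(q(e_jg_j)\,w_{e_{j+1}}\big)\ne0\qquad(1\le j<n).
\]
None of these expressions vanishes identically on the product of the quadrics. If
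$e_{j+1}\ne\bar e_j$, the two edges have independent parameters, and we can take $\lambda_{e_j}$ to be
$\lambda_{C_{e_j}}$ and $w_{e_{j+1}}$ to be the constant $1$. If $e_{j+1}=\bar e_j$, the expression is
$-\lambda_{e_j}(g'w_{e_j})$ with $g'=q(e_jg_je_j^{-1})$. Since the loop is reduced and $q$ is injective
on vertex groups, $g'\notin C_{e_j}$, and \eqref{separate} applies.

An irreducible complex variety is not a countable union of proper subvarieties. So we can choose the
parameters to satisfy all these conditions at once. For each $g$ as above, $\rho_t(g)$ is then a
non-constant polynomial in $t$. The $\rho_t$ are injective on the vertex groups, so $\rho_t$ is faithful
on $\Pi$ for all but countably many $t$.
\end{proof}

\end{document}
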